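\documentclass[a4paper,12pt]{article}
\usepackage[hmargin=2cm,vmargin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }

\title{Front progression in the Fredrickson--Andersen model:\\
limit shape and cutoff in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the one-spin facilitated Fredrickson--Andersen model on $\Z^d$, a site is
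refreshed, and then becomes empty with probability $q$, only when one of its
neighbours is empty. This model is neither attractive nor oriented. For every
$d\geq 2$ and every $q$ above a threshold $q_0(d)<1/2$, we show that there is a
norm such that, from any initial configuration, the time $t$ needed to empty a
site equals its distance to the initial vacancies, up to $O(\sqrt t\log^2t)$.
We deduce a shape theorem, convergence in total variation on the whole region
behind the front, and cutoff in boxes and on tori. To our knowledge, these are
the first shape theorem and the first cutoff for a non-oriented kinetically
constrained model in dimension greater than one at a density $q<1$. In place of
attractiveness we use a signed duality, which makes mean passage times monotone
in the initial configuration up to an additive constant.
\end{abstract}

\noindent Keywords: shape theorem, cutoff, kinetically constrained models,
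non-attractive dynamics, duality.

\section{Introduction}

Kinetically constrained spin models (KCSM) are Glauber dynamics, reversible for
a product measure, in which a site can be updated only if enough sites around it
are empty. They come from the physics of glasses; see \cite{HTbook} for a survey.
The simplest isotropic one is the one-spin facilitated model of Fredrickson and
Andersen \cite{FA}, or FA-1f. Each site of $\Z^d$ that has an empty neighbour is
refreshed at rate one. It becomes empty with probability $q$ and occupied with
probability $p=1-q$. A single vacancy in an occupied lattice creates a growing
region of mobility, and one would like to know whether this region has a
deterministic shape. For $q=1$ the model is of Richardson type \cite{Richardson}
and subadditivity gives the answer. For $q<1$ an additional vacancy can cause the
loss of other vacancies, so the process is not attractive, and it is not even
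clear that more vacancies make the front faster.

The first shape theorem for a KCSM is due to Blondel \cite{Blondel}, for the
one-dimensional East model. Ganguly, Lubetzky and Martinelli \cite{GLM} then
obtained a central limit theorem and cutoff. For FA-1f on $\Z$, the corresponding
results were proved by Blondel, Deshayes and Toninelli \cite{BDT} and by Ertul
\cite{Ertul}, for $q$ above roughly $0.76$. These proofs rest on the ergodicity
of the process seen from the front, and they use the fact that the front is a
single point. In higher dimension, cutoff is known for the East model at small
and at large $q$ \cite{CouzinieM,CampaillaM}. Very recently, Lin and Smith
\cite{LinSmith}, building on \cite{Chleboun}, proved cutoff for the North-East
model, as well as the limit shape conjectured in \cite{KL}. All these
higher-dimensional models are \emph{oriented}: a site never influences the sites
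that facilitate it. For FA-1f in dimension $d\geq2$, local convergence to
equilibrium was proved for $q>1/2$ in \cite{BCMRT}, and the mixing time was shown
to be linear for $q$ close to $1$ in \cite{HT}. Neither result gives a speed to
the front. The existence of a limit shape and cutoff without orientation is
raised as an open problem in \cite[Section 4]{HT} and \cite[Chapter 7]{HTbook};
see also \cite{MST} for related questions on FA-1f.

\medskip

We settle both questions for FA-1f in every dimension, for all $q\in(q_0,1)$,
where $q_0=q_0(d)<1/2$. Write $w(t)=\sqrt t\,\log^2(t+2)$. The main result
(Theorem~\ref{th:shape}) provides a norm $\|\cdot\|$, with unit ball
$\mathcal S$, which governs the front for \emph{every} initial configuration.
In particular, starting from any finite non-empty set of vacancies, almost surely
for $t$ large,
\[
(t-Cw(t))\,\mathcal S\cap\Z^d\ \subset\
\{\text{sites that have been empty by time }t\}\ \subset\ (t+Cw(t))\,\mathcal S .
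\]
On the whole inner set, the configuration is close to equilibrium in total
variation (Theorem~\ref{th:behind}). Finally, there is cutoff with window
$O(w(n))$ in a box of side $n$ with empty boundary, at time $\frac n2\|e_1\|$,
and on the torus of side $n$, at time $\frac n2\|(1,\dots,1)\|$
(Theorem~\ref{th:cutoff}).

Our range contains all of $[1/2,1)$, but it extends only slightly below $1/2$.
The same statements should hold for every $q>0$. We do not prove this.

\subsection*{Guide to the proofs}

The starting point is a duality between FA-1f and a second process, in which each
vacancy refreshes all its neighbours at once. If $\xi$ and $\zeta$ are the sets of
vacancies of the two processes, the duality function is
$(-p/q)^{|\xi\cap\zeta|}$. This kind of identity is not new. The same function
gives the self-duality of the variant of FA-1f with additive rates, the biased
annihilating branching process \cite{SL,JMS}. At $q=1/2$ it is a cancellative
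duality \cite{Griffeath}. See also \cite{GM} for a recent use of positivity as a
substitute for monotonicity in spin systems.

The dual is not attractive either. Moreover the duality function changes sign, and
it is unbounded when $q<1/2$. What we use is its \emph{integral over time}. As long
as $\xi$ and $\zeta$ have not met, the function equals $1$. Once they have met, we
show that its expectation decays quickly, uniformly in everything else. Hence the
integral is a mean hitting time, up to a constant. Computing it from both sides
gives the key result of the paper (Theorem~\ref{th:symmetry}): the mean time for
FA-1f to go from $\xi$ to $\zeta$ and the mean time for the dual to go from
$\zeta$ to $\xi$ differ by a bounded amount. The initial condition has become a
target, and a larger target is hit sooner. Thus mean passage times are monotone in
the initial condition up to a constant, and Lipschitz for the Hausdorff distance.
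This occupies Section~\ref{sec:comparison}.

Section~\ref{sec:shape} turns these two properties into a shape theorem.
Monotonicity gives subadditivity of the means. The Lipschitz bound controls the
increments in time of the Doob martingale of a passage time, and so gives
concentration. Martingale methods for passage times go back to Kesten
\cite{Kesten}; the version which follows the growing set appears in \cite{AC}
and in \cite{LinSmith}. The rate of convergence of the means comes from a convex
hull argument in the spirit of \cite{Alexander,Tessera}.

In Section~\ref{sec:behind} we show, by an entropy estimate, that a region visited
by the front relaxes in polylogarithmic time. Cutoff follows.

\section{Model}

\subsection{Setting and notation}

Fix $d\geq2$ and $q\in(0,1)$. We write $|x|$ for the Euclidean norm, $B(x,r)$ for
the Euclidean ball in $\Z^d$, $\dist$ for the Euclidean distance, and $N_x$ for the
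set of the $2d$ neighbours of $x$. A configuration is identified with its set of
vacancies. Under the product measure $\mu$, each site is empty with probability
$q$. We write $\mu_A$ for the average over the sites of $A$, and $\Var_x$ for the
variance over the site $x$.

FA-1f is the Markov process $(\xi_t)$ with generator
\[
\mathcal Lf(\xi)=\sum_{x}c_x(\xi)\,(\mu_xf-f)(\xi),
\qquad c_x(\xi)=\one_{\{\xi\cap N_x\neq\emptyset\}}.
\]
It is reversible for $\mu$. The \emph{dual process} $(\zeta_t)$ has generator
\[
\mathcal L^*g(\zeta)=\sum_{x\in\zeta}(\mu_{N_x}g-g)(\zeta).
\]
Both are built from independent rate-one Poisson clocks at the sites, and from
independent coins which show ``empty'' with probability $q$. For FA-1f, a ring at
$x$ carries one coin. The ring is \emph{legal} if $c_x=1$, and then $x$ takes the
value of the coin. For the dual, a ring at $x$ carries $2d$ coins, which are copied
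to $N_x$ if $x$ is empty. For both processes a finite non-empty configuration stays
finite and non-empty.

We write $\P_\xi,\E_\xi$ for FA-1f and $\P^*_\zeta,\E^*_\zeta$ for the dual.
The passage times are
\[
\tau(A)=\inf\{t\geq0:\xi_t\cap A\neq\emptyset\},\qquad
\tau^*(A)=\inf\{t\geq0:\zeta_t\cap A\neq\emptyset\}.
\]
Braces around singletons are dropped. A statement made \emph{for both processes}
is written in the notation of FA-1f.

The letters $c,C$ denote positive constants that depend only on $d$ and $q$ and may
change from line to line. An event holds \emph{with overwhelming probability in
$n$} (w.o.p.) if, for every $k$, it fails with probability at most $C_kn^{-k}$,
where $C_k$ depends only on $k,d,q$. This is preserved by intersecting polynomially
many events. We shall use that $w$ is increasing and that, for $t\geq1$,
\begin{equation}\label{eq:w}
\sum_{j\geq0}2^{-j}w(2^jt)\leq Cw(t),\qquad
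\sum_{j\geq0}w(\rho^jt)\leq C(\rho)\,w(t)\quad(0<\rho<1).
\end{equation}

\subsection{Results taken from the literature}

The first one is the positivity of the spectral gap of the East model.

\begin{prop}[\cite{AD,CMRT}]\label{prop:east}
Let $z_0,\dots,z_k$ be distinct sites and $A=\{z_1,\dots,z_k\}$. If $z_0$ is held
empty, then for every function $g$,
\[
\Var_{\mu_A}(g)\leq C\sum_{i=1}^k
\mu_A\big(\one_{\{z_{i-1}\text{ empty}\}}\Var_{z_i}g\big),
\]
where $C$ does not depend on $k$.
\end{prop}

We also need two classical facts on entropy \cite{DSC}. If $f$ is a probability
density with respect to $\mu$ on a finite set of sites, then
\begin{equation}\label{eq:lsi}
\mu(f\log f)\leq C\sum_x\mu\big(\Var_x\sqrt f\big).
\end{equation}
If $f_t$ is the density at time $t$ of a finite Markov chain that is reversible for
$\mu$ and has Dirichlet form $\mathcal D$, then
\begin{equation}\label{eq:dissipation}
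\frac{d}{dt}\,\mu(f_t\log f_t)\leq-\mathcal D\big(\sqrt{f_t}\big).
\end{equation}

\section{Preliminary results}

Call \emph{chain} a sequence of rings at increasing times, in which consecutive
sites are at distance at most $2$.

\begin{lemma}[Finite speed of propagation]\label{lem:fsp}
The probability that a given time interval of length $t$ contains a chain of $k$
rings starting at a given site is at most $(5^dt)^k/k!$. Consequently there is
$\overline v$ such that the following holds for both processes whenever
$R\geq\overline vt$. Two copies which have the same initial configuration, rings and
coins in $B(x,R)$ agree on $B(x,R/2)$ during $[0,t]$, whatever happens outside
$B(x,R)$, except with probability $Ce^{-cR}$.
\end{lemma}

\begin{proof}
There are at most $5^{dk}$ possible sequences of sites. Each of them rings in the
right order with probability at most $t^k/k!$. A discrepancy between the two copies
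can only travel along a chain.
\end{proof}

The next lemma says that the front moves at least linearly. For FA-1f with $q>1/2$,
the drift of the closest vacancy was exploited in \cite{BCMRT}.

\begin{lemma}\label{lem:drift}
There is $q_1=q_1(d)\in[1/4,1/2)$ such that for each $q>q_1$ there is $\lambda>0$
with the following properties. For both processes, all $\xi\neq\emptyset$, all
$x$ and all $t\geq0$:
\begin{enumerate}
\item[(a)] $\E_\xi\, e^{\lambda\dist(x,\xi_t)}\leq
C\big(1+e^{\lambda\dist(x,\xi)-ct}\big)$;
\item[(b)] $\P_\xi(\tau(x)>t)\leq Ce^{\lambda\dist(x,\xi)-ct}$, and in particular
$\E_\xi\tau(x)\leq C(1+\dist(x,\xi))$;
\item[(c)] $\P_\xi(x\in\xi_t)\geq c$ if $t\geq1$ and $\dist(x,\xi)\leq ct$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $x=0$. We follow a tagged vacancy $Y_t$, which starts from a vacancy closest to
$0$. Put $u=-Y/|Y|$ (any unit vector if $Y=0$). Let $u_1\geq\dots\geq u_d$ be the
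absolute values of the coordinates of $u$, so that $u_1\geq d^{-1/2}$. The
\emph{gain} of a jump $Y\to Y+z$ is $\langle z,u\rangle$. Let $\Gamma$ be the sum of
the gains of all possible jumps, weighted by their rates. Say that $Y$ is
\emph{isolated} if none of its neighbours is empty. We define the jumps so that
\begin{equation}\label{eq:gain}
\Gamma\geq-C(1/2-q)_+\ \text{ always},\qquad
\Gamma\geq qu_1\ \text{ when $Y$ is isolated},
\end{equation}
with $C$ depending only on $d$.

\step{Step 1: FA-1f.}
Let $e$ be a unit lattice vector with $\langle e,u\rangle=u_1$. A ring at $Y+e$ is
legal. If its coin shows ``empty'', the tag moves to $Y+e$. When the site $Y$ is
filled, the tag moves to an empty neighbour. The first kind of jump has rate $q$
and gain $u_1$. The second has rate at most $p$ and gain at least $-u_1$, and it
cannot occur when $Y$ is isolated. This gives \eqref{eq:gain}.

\step{Step 2: The dual.}
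When a vacancy $z\in\{Y\}\cup N_Y$ rings, the tag moves to a point that maximises
$\langle\cdot,u\rangle$ among $z$ and the neighbours of $z$ that are empty after the
ring. The mean gain is $\langle z-Y,u\rangle+a$, where
$a=\sum_{j=1}^dqp^{j-1}u_j$. Hence $\Gamma=a\geq qu_1$ when $Y$ is isolated, and in
general
\[
\Gamma\geq a-\sum_{i=1}^d(u_i-a)_+ .
\]
The right side is increasing and Lipschitz in $a$. The number $a$ is Lipschitz in
$q$, and non-decreasing in $q$ because it is an expected maximum. So it suffices to
show that the right side is non-negative for $q=1/2$. With $k=\#\{i:u_i>a\}$, it
equals
\[
(k+1)a-\sum_{i\leq k}u_i\ \geq\ \sum_{i\leq k}\big((k+1)2^{-i}-1\big)u_i .
\]
For $j\leq k$, the sum of the first $j$ coefficients is
$(k+1)(1-2^{-j})-j\geq1-(j+1)2^{-j}\geq0$. Since $(u_i)$ is non-negative and
non-increasing, summation by parts concludes.

\step{Step 3: Conclusion.}
In both cases $Y$ jumps at rate at most $2d+1$, by a distance at most $2$. A jump of
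gain $g$ increases $|Y|$ by at most $-g+C/(1+|Y|)$.

With probability at least $cp^{2d}$, the tag does not move during $[0,1]$ and is
isolated during $[1/2,1]$. Indeed, for FA-1f, require one ring before time $1/2$ at
each neighbour of $Y_0$. For the dual, require one ring before time $1/2$ at $Y_0$.
In both cases, require that all the corresponding coins show ``occupied'' and that
there is no other ring in $B(Y_0,2)$ during $[0,1]$. By \eqref{eq:gain}, for any
configuration and any position of the tag,
\[
\E|Y_1|-|Y_0|\leq-c\,qp^{2d}+C(1/2-q)_++C/(1+|Y_0|),
\]
with constants depending only on $d$. For a suitable $q_1<1/2$ and each $q>q_1$, the
right side is at most $-c$ as soon as $|Y_0|$ exceeds a constant $R$.

The displacement in unit time has Poisson tails. So, for $\lambda$ small,
$V_t=e^{\lambda|Y_t|}$ satisfies $\E V_1\leq e^{-c}V_0$ when $|Y_0|>R$, and
$\E\sup_{s\leq1}V_s\leq CV_0$ always. Iterating gives (a).

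By prescribing the rings and coins near $0$, we see that
$\P_\xi(0\in\xi_1)\geq c(r)>0$ whenever $\dist(0,\xi)\leq r$. Together with (a) at
time $t-1$, this gives (c). It also shows that, for a large enough constant $A$,
\[
\E\big[(V_1+A)\one_{\{\tau(0)>1\}}\big]\leq(1-c)(V_0+A)
\]
for every starting point. Iterating gives (b).
\end{proof}

\section{Comparison of fronts}\label{sec:comparison}

In this section $\xi$ and $\zeta$ are finite. Set
\[
\theta=-p/q,\qquad\Theta=\max(1,|\theta|),\qquad
K_t(\xi,\zeta)=\E_\xi\big[\theta^{|\xi_t\cap\zeta|}\big].
\]
The value of $\theta$ is dictated by the identity $p+q\theta=0$. It implies that
averaging $\theta^{|\xi\cap\zeta|}$ over the state of $\xi$ at one site of $\zeta$
gives zero.

\subsection{Duality}

\begin{lemma}\label{lem:duality}
For every $q\in(0,1)$, we have
$K_t(\xi,\zeta)=\E^*_\zeta\big[\theta^{|\xi\cap\zeta_t|}\big]$.
\end{lemma}

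\begin{proof}
Let $D(\xi,\zeta)=\theta^{|\xi\cap\zeta|}$. As a function of $\xi$, it satisfies
$\mu_xD=0$ for $x\in\zeta$ and $\mu_xD=D$ otherwise. As a function of $\zeta$, it
satisfies $\mu_{N_x}D=0$ if $c_x(\xi)=1$ and $\mu_{N_x}D=D$ otherwise. Therefore
\[
\mathcal LD(\cdot,\zeta)(\xi)=-\sum_{x\in\zeta}c_x(\xi)D(\xi,\zeta)
=\mathcal L^*D(\xi,\cdot)(\zeta).
\]
On a finite torus, the two generators act on different variables and so they
commute. Hence $e^{t\mathcal L}D=e^{t\mathcal L^*}D$. Since $D(\cdot,\zeta)$ and
$D(\xi,\cdot)$ are local functions, Lemma~\ref{lem:fsp} lets us pass to the limit of
a large torus.
\end{proof}

Apply the Markov property first to FA-1f and then to the dual. For independent
processes started from $\xi$ and $\zeta$, we get
\begin{equation}\label{eq:twosided}
K_{s+t+r}(\xi,\zeta)=\E_\xi\,\E^*_\zeta\,K_t(\xi_s,\zeta_r).
\end{equation}

\subsection{Cancellations at the contact}

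When $q<1/2$, every site of contact multiplies $|D|$ by $|\theta|>1$. It also offers
a chance of exact cancellation, and the next lemma shows that this second effect
wins. Let $\delta=e^{-3^d}/8$. Choose $q_0\in[q_1,1/2)$ such that
\begin{equation}\label{eq:q0}
\Theta^{5^d}\leq(1+\delta)^{1/2}\qquad\text{for all }q>q_0 .
\end{equation}
\emph{From now on we assume $q\in(q_0,1)$.}

\begin{lemma}\label{lem:cancel}
For $t\leq1$ we have $|K_t(\xi,\zeta)|\leq\Theta^{|\xi\cap\zeta|}$. Moreover
$|K_1(\xi,\zeta)|\leq e^{-c|\xi\cap\zeta|}$.
\end{lemma}

\begin{proof}
We prove the second bound first. Let $Q_x=x+\{-1,0,1\}^d$. We run FA-1f during
$[0,1]$ and start \emph{trials} at some sites of $\zeta$.
\begin{itemize}
\item Choose a maximal set $X\subset\xi\cap\zeta$ whose cubes $Q_x$ are disjoint.
A trial starts at time $0$ at each $x\in X$. It succeeds if there are exactly two
rings in $Q_x$ during $[0,1]$: first one at $x+e_1$ whose coin shows ``empty'', then
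one at $x$. Both rings are then legal.
\item When a legal ring occurs at $x\in\zeta$, a trial starts at $x$, provided $Q_x$
is disjoint from the cubes of all earlier trials. It succeeds if there is no further
ring in $Q_x$ up to the final time.
\end{itemize}
Given the past at its starting time, each trial succeeds with probability at least
$e^{-3^d}q/2\geq\delta$. Let $J$ be the number of trials. A site of $\xi_1\cap\zeta$
either belongs to $\xi\cap\zeta$ or has had a legal ring. In both cases its cube
meets the cube of a trial. Hence
\begin{equation}\label{eq:count}
|\xi_1\cap\zeta|\leq5^dJ,\qquad J\geq|X|\geq5^{-d}|\xi\cap\zeta| .
\end{equation}

\step{Step 1: One success cancels everything.}
If the trial at $x$ succeeds, then the last ring at $x$ is legal and no neighbour of
$x$ rings after it. Changing the coin of that ring changes the final state of $x$.
It does not change the final state of any other site, the legality of any ring, the
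set of trials, or their outcomes. Order the sites of $\zeta$. The event that $x$ is
the first site with a successful trial and that $x$ rings exactly $k$ times thus
does not depend on the $k$-th coin at $x$. Averaging over this coin, and summing
over $x$ and $k$, we obtain
\[
\E_\xi\big[\theta^{|\xi_1\cap\zeta|};\ \text{some trial succeeds}\big]=0 .
\]

\step{Step 2: Many failures are unlikely.}
Let $(\F_s)$ be the filtration of the rings and coins. For $x\in\zeta$, let
$\sigma_x$ be the starting time of the trial at $x$ ($\sigma_x=\infty$ if there is
none), and let $G_x$ be the event that this trial succeeds. The process
\[
M^x_s=1+\one_{\{\sigma_x\leq s\}}
\big(\P(G_x\mid\F_{\sigma_x})-\P(G_x\mid\F_s)\big)
\]
is a martingale of finite variation with values in $[0,2]$. It jumps only at rings in
$Q_x$ after $\sigma_x$. The cubes of the trials are disjoint, so two of these
martingales never jump together. Hence $\prod_{x\in\zeta}M^x$ is a martingale of mean
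$1$. If the trial at $x$ fails, then $M^x_1\geq1+\delta$. Therefore
\[
\E_\xi\big[(1+\delta)^J;\ \text{no trial succeeds}\big]\leq1 .
\]

Combining the two steps with \eqref{eq:q0} and \eqref{eq:count},
\[
|K_1(\xi,\zeta)|\leq\E_\xi\big[(1+\delta)^{J/2};\ \text{no trial succeeds}\big]
\leq(1+\delta)^{-|X|/2}\leq e^{-c|\xi\cap\zeta|}.
\]
For the first bound, repeat the argument on $[0,t]$ with only the second kind of
trial. Then \eqref{eq:count} is replaced by
$|\xi_t\cap\zeta|\leq|\xi\cap\zeta|+5^dJ$.
\end{proof}

\begin{prop}\label{prop:decay}
If $\xi\cap\zeta\neq\emptyset$, then $|K_t(\xi,\zeta)|\leq Ce^{-c\sqrt t}$ for all
$t\geq1$.
\end{prop}

\begin{proof}
Write $t=2s+1$. By \eqref{eq:twosided} and Lemma~\ref{lem:cancel},
\[
|K_t(\xi,\zeta)|\leq\E_\xi\E^*_\zeta\,e^{-c|\xi_s\cap\zeta_s|}.
\]
We may assume that $s$ is large and that $0\in\xi\cap\zeta$. Let
$A=\lceil3\overline v\rceil$, $k=\lfloor\varepsilon\sqrt s\rfloor$, and $x_i=iAk\,e_1$
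for $1\leq i\leq k$. Then $|x_i|\leq A\varepsilon^2s$. Let $c_0$ be the constant of
Lemma~\ref{lem:drift}(c). If $\varepsilon$ is a small enough constant,
Lemma~\ref{lem:drift}(a) shows that, except with probability $Ce^{-ck}$, both
$\xi_{s-k}$ and $\zeta_{s-k}$ have a vacancy within distance $c_0k$ of every $x_i$.

Condition on such configurations at time $s-k$. During $[s-k,s]$, run for each $i$ a
copy of each process which uses only the rings in $B(x_i,Ak/3)$. These $2k$ copies
are independent. By Lemma~\ref{lem:fsp}, each agrees at $x_i$ with the true process,
except with probability $Ce^{-ck}$. By Lemma~\ref{lem:drift}(c), each therefore has
$x_i$ empty at time $s$ with probability at least $c$. So, outside an event of
probability $Ce^{-ck}$, the variable $|\xi_s\cap\zeta_s|$ is at least a sum of $k$
independent Bernoulli variables of mean at least $c$. The result follows.
\end{proof}

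\subsection{Monotonicity of mean passage times}

We now reach the central result of the paper. Its constant does not depend on the
sizes, the shapes or the distance of the two sets.

\begin{theorem}\label{th:symmetry}
For all finite non-empty $\xi$ and $\zeta$,
\[
\big|\E_\xi\tau(\zeta)-\E^*_\zeta\tau^*(\xi)\big|\leq C .
\]
\end{theorem}

\begin{proof}
Both times vanish if the sets meet, so assume that they are disjoint. Let
$\tau=\tau(\zeta)$. By the strong Markov property,
\[
K_t(\xi,\zeta)=\P_\xi(\tau>t)+
\E_\xi\big[\one_{\{\tau\leq t\}}K_{t-\tau}(\xi_\tau,\zeta)\big].
\]
We have $|\xi_\tau\cap\zeta|=1$. So Lemma~\ref{lem:cancel} and
Proposition~\ref{prop:decay} give $\int_0^\infty|K_s(\xi_\tau,\zeta)|\,ds\leq C$.
Hence
\[
\Big|\int_0^\infty K_t(\xi,\zeta)\,dt-\E_\xi\tau(\zeta)\Big|\leq C .
\]
By Lemma~\ref{lem:duality} the same computation applies to the dual, which has
between $1$ and $2d$ vacancies in $\xi$ at time $\tau^*(\xi)$. So the same integral
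is also within $C$ of $\E^*_\zeta\tau^*(\xi)$.
\end{proof}

\begin{corol}\label{cor:compare}
For both processes, if $\xi,\xi'$ are finite and non-empty and every point of $\xi$
is within distance $r$ of $\xi'$, then for every $x$,
\[
\E_{\xi'}\tau(x)\leq\E_\xi\tau(x)+C(1+r).
\]
\end{corol}

\begin{proof}
At time $\tau^*(\xi)$, the dual started from $x$ has a vacancy within distance $r$ of
$\xi'$. By the strong Markov property and Lemma~\ref{lem:drift}(b),
$\E^*_x\tau^*(\xi')\leq\E^*_x\tau^*(\xi)+C(1+r)$. Apply Theorem~\ref{th:symmetry} to
both sides. To get the statement for the dual, exchange the two processes.
\end{proof}

\section{Front speed and limit shape}\label{sec:shape}

Let $m(x)=\E_0\tau(x)$ be the mean passage time of FA-1f from a single vacancy.

\subsection{Concentration}

\begin{prop}\label{prop:conc}
For both processes, if $\emptyset\neq\xi\subset B(x,n)$, then w.o.p.\ in $n$,
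\[
|\tau(x)-\E_\xi\tau(x)|\leq w(n).
\]
\end{prop}

\begin{proof}
Write $\tau=\tau(x)$ and $h(\eta)=\E_\eta\tau(x)$. By Lemma~\ref{lem:drift}(b),
$\E_\xi\tau^2\leq Cn^2$, and there is an integer $N\leq Cn$ such that $\tau\leq N$
w.o.p. Consider the martingale
\[
M_j=\E_\xi[\tau\mid\F_j]=j\wedge\tau+h(\xi_{j\wedge\tau}),\qquad
\Delta_j=M_{j+1}-M_j .
\]

By Lemma~\ref{lem:fsp}, w.o.p.\ all vacancies stay in a ball of radius $Cn$ up to time
$N$, and no interval $[j,j+1]$ with $j<N$ contains a chain of $\lceil\log n\rceil$
rings starting within distance $1$ of this ball. In both processes, a vacancy can be
created or removed only if a neighbouring site is empty, and that neighbour stays
empty at that instant. Follow these neighbours backwards in time from a point of
$\xi_s$, or forwards in time from a point of $\xi_j$. This produces a chain. So
w.o.p.\ the Hausdorff distance between $\xi_j$ and $\xi_s$ is at most $C\log n$, for
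all $j<N$ and $s\in[j,j+1]$. By Corollary~\ref{cor:compare}, w.o.p.\
$|\Delta_j|\leq b:=C\log n$ for all $j<N$.

Let $\Delta'_j=\Delta_j\one_{\{|\Delta_j|\leq b\}}-
\E_\xi[\Delta_j\one_{\{|\Delta_j|\leq b\}}\mid\F_j]$. Since
$\E_\xi\Delta_j^2\leq Cn^2$, the Cauchy--Schwarz inequality gives, for every $k$,
\[
\E_\xi|\Delta_j-\Delta'_j|\leq2\,\E_\xi\big[|\Delta_j|;|\Delta_j|>b\big]
\leq C_kn^{-k}.
\]
Thus $\sum_{j<N}|\Delta_j-\Delta'_j|\leq1$ w.o.p. By Azuma's inequality,
\[
\P_\xi\Big(\Big|\sum_{j<N}\Delta'_j\Big|>w(n)/2\Big)
\leq2e^{-cw(n)^2/(Nb^2)}\leq2e^{-c\log^2n}.
\]
It remains to note that $M_N=\tau$ on $\{\tau\leq N\}$.
\end{proof}

Concentration for the dual shows that several vacancies cannot cooperate to go
faster than the best of them.

\begin{corol}\label{cor:min}
For FA-1f started from $\xi$, with $\emptyset\neq\xi\subset B(x,n)$, w.o.p.\ in $n$,
\[
\Big|\tau(x)-\min_{y\in\xi}m(x-y)\Big|\leq Cw(n).
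\]
\end{corol}

\begin{proof}
Start the dual from $x$. By Proposition~\ref{prop:conc} and
Theorem~\ref{th:symmetry}, w.o.p.\ $|\tau^*(y)-m(x-y)|\leq Cw(n)$ for all
$y\in\xi$. Now $\tau^*(\xi)=\min_{y\in\xi}\tau^*(y)$, and its second moment is at
most $Cn^2$. So $\E^*_x\tau^*(\xi)$ is within $Cw(n)$ of $\min_{y\in\xi}m(x-y)$.
By Theorem~\ref{th:symmetry}, so is $\E_\xi\tau(x)$. Conclude with
Proposition~\ref{prop:conc}.
\end{proof}

\subsection{Mean passage times}

\begin{prop}\label{prop:mean}
There is a norm $\|\cdot\|$ on $\R^d$, invariant under permutations and sign changes
of the coordinates, such that for all $x\in\Z^d$,
\[
\|x\|-C\leq m(x)\leq\|x\|+Cw(|x|).
\]
\end{prop}

\begin{proof}
\textbf{Step 1: The norm.}
At time $\tau(x)$ the configuration contains $x$. The strong Markov property and
Corollary~\ref{cor:compare} with $r=0$ give
\begin{equation}\label{eq:subadd}
m(x+y)\leq m(x)+m(y)+C .
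\end{equation}
By Lemmas~\ref{lem:fsp} and~\ref{lem:drift}(b), $c|x|-C\leq m(x)\leq C|x|$. So
$\|x\|=\lim_km(kx)/k$ exists, is at most $m(x)+C$, and extends to a norm on $\R^d$
with the symmetries of the lattice. Let $\mathcal S$ be its closed unit ball, and let
$S_t=\{x\in\Z^d:m(x)\leq t\}$.

\step{Step 2: Splitting.}
We claim that, for $t$ large,
\begin{equation}\label{eq:split}
S_{2t}\subset S_{t+C_1w(t)}+S_{t+C_1w(t)} .
\end{equation}
Let $x\in S_{2t}$, so that $|x|\leq Ct$. If $m(x)\leq t+C_1w(t)$, write $x=x+0$.
Otherwise run FA-1f from $0$. If $C_1$ is large, then by Lemma~\ref{lem:fsp} and
Proposition~\ref{prop:conc} the following hold w.o.p.\ in $t$:
\[
\xi_t\subset B(0,Ct),\qquad m(y)\leq t+Cw(t)\ \text{ for all }y\in\xi_t,\qquad
t<\tau(x)\leq2t+Cw(t).
\]
Apply Corollary~\ref{cor:min} to the process restarted from $\xi_t$. It shows that
w.o.p.\ some $y\in\xi_t$ satisfies $m(x-y)\leq\tau(x)-t+Cw(t)\leq t+Cw(t)$. Then
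$x=y+(x-y)$ is the required decomposition.

\step{Step 3: The convex hull of $S_t$ is large enough.}
For $t$ large, put $t_0=t$ and $t_{k+1}=2(t_k-C_1w(t_k))$. By \eqref{eq:w},
$2^{-k}t_k$ decreases to a limit $t_\infty\geq t-Cw(t)$. By \eqref{eq:split},
$S_{t_{k+1}}\subset S_{t_k}+S_{t_k}$, and so $S_{t_k}\subset2^k\conv(S_t)$. If
$z$ is rational and $\|z\|<1$, then by the definition of the norm, $t_kz$ stays at
bounded distance from $S_{t_k}$ as $k\to\infty$. Dividing by $2^k$ gives
$t_\infty z\in\conv(S_t)$. Hence
\begin{equation}\label{eq:hull}
(t-Cw(t))\,\mathcal S\subset\conv(S_t).
\end{equation}

\step{Step 4: Filling the hull.}
Let $r=\|x\|$ be large and let $s=r/(2d+2)$. By \eqref{eq:hull} there is
$t\leq s+Cw(r)$ with $s\mathcal S\subset\conv(S_t)$. By Carath\'eodory's theorem,
\[
x=\sum_{i=0}^d\alpha_iy_i,\qquad y_i\in S_t,\quad\alpha_i\geq0,\quad
\sum_i\alpha_i=2d+2 .
\]
Let $k=\sum_i\lfloor\alpha_i\rfloor\geq d+1$ and
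$x'=x-\sum_i\lfloor\alpha_i\rfloor y_i\in\Z^d$. Since $\|y_i\|\leq t+C$, and by
\eqref{eq:subadd},
\[
\|x'\|\leq(2d+2-k)(t+C)\leq\tfrac23r,\qquad m(x)\leq k(t+C)+m(x').
\]
Therefore
\[
m(x)-\|x\|\leq m(x')-\|x'\|+(2d+2)(t+C)-r\leq m(x')-\|x'\|+Cw(r).
\]
Iterate until the remainder is bounded, and use \eqref{eq:w}.
\end{proof}

\subsection{The shape theorem}

For $\xi\subset\Z^d$, let $\varrho(x,\xi)=\inf_{y\in\xi}\|x-y\|$.

\begin{theorem}\label{th:shape}
Let $d\geq2$ and $q\in(q_0,1)$. For FA-1f started from any $\xi\subset\Z^d$, finite
or not, for any $x\in\Z^d$ and any $n\geq1$, w.o.p.\ in $n$,
\begin{equation}\label{eq:main}
\big|\tau(x)\wedge n-\varrho(x,\xi)\wedge n\big|\leq Cw(n).
\end{equation}
If $\xi$ is finite and non-empty, then $\P_\xi$-almost surely, for all $t$ large
enough,
\[
(t-Cw(t))\,\mathcal S\cap\Z^d\subset\{x:\tau(x)\leq t\}\subset(t+Cw(t))\,\mathcal S .
\]
\end{theorem}

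\begin{proof}
Replace $\xi$ by $\xi\cap B(x,Cn)$ with $C$ large. This does not change
$\varrho(x,\xi)\wedge n$. By Lemma~\ref{lem:fsp}, w.o.p.\ it does not change
$\tau(x)\wedge n$. If the new set is empty, both quantities equal $n$. Otherwise
\eqref{eq:main} follows from Corollary~\ref{cor:min} and
Proposition~\ref{prop:mean}.

For finite $\xi$, the difference $\varrho(x,\xi)-\|x\|$ is bounded. Take $n=2\|x\|$
in \eqref{eq:main}. By the Borel--Cantelli lemma, almost surely
$|\tau(x)-\|x\||\leq Cw(\|x\|)$ for all but finitely many $x$. Since every $\tau(x)$
is almost surely finite, the inclusions follow.
\end{proof}

\section{Equilibrium behind the front}\label{sec:behind}

\subsection{Relaxation of a visited region}

In this subsection $\Lambda$ is either the torus $(\Z/n\Z)^d$, or a subset of $\Z^d$
with $|\Lambda|\leq n^{d+2}$. In the second case we use the \emph{empty boundary
condition}: sites outside $\Lambda$ are empty for ever, and are counted as points of
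$\xi_t$. Let $\ell=\lceil\log^2n\rceil$ and $T=\ell^{2d+1}$.

\begin{lemma}\label{lem:persist}
There is $C_2$ such that for FA-1f on $\Lambda$, if $\dist(x,\xi_0)\leq\ell$ and
$t\leq n^3$, then w.o.p.\ $\dist(x,\xi_t)\leq C_2\ell$.
\end{lemma}

\begin{proof}
If $B(x,C_2\ell)$ contains a site outside $\Lambda$, there is nothing to prove. On
$\Z^d$, Lemma~\ref{lem:drift}(a) provides a constant $A$ such that
\[
\P(\dist(x,\xi_s)>2\ell)\leq Ce^{-\lambda\ell}\quad(s\leq A\ell),\qquad
\P(\dist(x,\xi_{A\ell})>\ell)\leq Ce^{-\lambda\ell}.
\]
If $C_2\geq4+\overline vA$, Lemma~\ref{lem:fsp} transfers these bounds to $\Lambda$,
up to an error $Ce^{-c\ell}$. Iterate over successive time intervals of length
$A\ell$.
\end{proof}

\begin{prop}\label{prop:relax}
Let $t_0\leq n^2$. Suppose that for each $x\in\Lambda$, w.o.p.\ there is a time
$s\leq t_0$ with $\dist(x,\xi_s)\leq\ell$. Then for every $k$,
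\[
\big\|\P(\xi_{t_0+T}\cap\Lambda\in\cdot)-\mu_\Lambda\big\|_{TV}\leq C_kn^{-k}.
\]
\end{prop}

\begin{proof}
Let $E_x$ be the event that some site $y\neq x$ within graph distance $C_3\ell$ of $x$
is empty. It does not depend on the state of $x$. Apply the strong Markov property
and Lemma~\ref{lem:persist} to the site $x+\lceil C_2\ell+1\rceil e_1$. For $C_3$
large, this shows that $\xi_t\in E_x$ w.o.p., for each $t\in[t_0,t_0+T]$.

On $E_x$, a vacancy $y\neq x$ closest to $x$ in graph distance is joined to $x$ by a
shortest path whose other sites lie in $\Lambda$. Along such a path, the East
constraint implies the FA-1f constraint. Apply Proposition~\ref{prop:east} to one
such path for each of the at most $C\ell^d$ possible $y$, and sum over $x$. For every
function $g$, we get
\[
\sum_{x\in\Lambda}\mu(\one_{E_x}\Var_xg)\leq C\ell^{2d}\,\mathcal D(g),\qquad
\mathcal D(g)=\sum_{z\in\Lambda}\mu(c_z\Var_zg).
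\]
Let $f_t$ be the density of $\xi_t$ with respect to $\mu_\Lambda$, and let
$H_t=\mu(f_t\log f_t)$. We have
$\mu(\one_{E_x^c}\Var_x\sqrt{f_t})\leq\P(\xi_t\notin E_x)$. By \eqref{eq:lsi} and
\eqref{eq:dissipation}, for $t\in(t_0,t_0+T]$,
\[
H_t\leq C\ell^{2d}\,\mathcal D(\sqrt{f_t})+C_kn^{-k}
\leq-C\ell^{2d}H_t'+C_kn^{-k}.
\]
Since $H_{t_0}\leq C|\Lambda|$, we obtain
$H_{t_0+T}\leq C|\Lambda|e^{-c\ell}+C_kn^{-k}$. Pinsker's inequality concludes.
\end{proof}

\begin{theorem}\label{th:behind}
Let $q\in(q_0,1)$, and consider FA-1f on $\Z^d$ started from any $\xi$. Let $t\geq1$,
and let $A$ be a set of at most $t^{d+1}$ sites $x$, all satisfying
$\varrho(x,\xi)\leq t-Cw(t)$. Then for every $k$,
\[
\big\|\P_\xi(\xi_t\cap A\in\cdot)-\mu_A\big\|_{TV}\leq C_kt^{-k}.
\]
\end{theorem}

\begin{proof}
We may assume that $t$ is large. Take $n=t$, and let $\Lambda$ be the set of sites
within distance $\overline vT$ of $A$. If $C$ is large, Theorem~\ref{th:shape} shows
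that w.o.p.\ every $x\in\Lambda$ has $\tau(x)\leq t-T$. By the strong Markov property
and Lemma~\ref{lem:drift}(a), w.o.p.\ $\dist(x,\xi_{t-T})\leq\ell$ for all
$x\in\Lambda$. Condition on such a configuration. By Lemma~\ref{lem:fsp}, during
$[t-T,t]$ the process agrees on $A$ w.o.p.\ with FA-1f on $\Lambda$. Apply
Proposition~\ref{prop:relax} with $t_0=0$.
\end{proof}

\subsection{Cutoff}

We consider two chains. The first is FA-1f on $\{1,\dots,n\}^d$ with empty boundary
condition; its stationary law is $\mu$. The second is FA-1f on $(\Z/n\Z)^d$,
restricted to configurations with at least one vacancy; its stationary law is $\mu$
conditioned on this event. Let $d_n(t)$ be the total variation distance to the
stationary law at time $t$, maximised over the initial configuration.

\begin{theorem}\label{th:cutoff}
Let $d\geq2$ and $q\in(q_0,1)$. Put $t_n=\frac n2\|e_1\|$ for the box and
$t_n=\frac n2\|(1,\dots,1)\|$ for the torus. Then, as $n\to\infty$,
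\[
d_n\big(t_n-Cw(n)\big)\longrightarrow1,\qquad
d_n\big(t_n+Cw(n)\big)\longrightarrow0 .
\]
\end{theorem}

\begin{proof}
On the torus the stationary law is within $p^{n^d}$ of $\mu$. In view of
Proposition~\ref{prop:relax}, it is therefore enough to prove two claims.
\begin{itemize}
\item[(U)] From any initial configuration, for each $x$, w.o.p.\
$\tau(x)\leq t_n+Cw(n)$.
\item[(L)] From some initial configuration, a fixed set of at least $\sqrt n$ sites
w.o.p.\ has no vacancy up to time $t_n-Cw(n)$.
\end{itemize}
Theorem~\ref{th:shape} and Lemma~\ref{lem:fsp} provide $\varepsilon>0$ with the
following property. If $B(z,a)$ is contained in the box, or if $a\leq n/4$ on the
torus, then from any configuration $\xi$, w.o.p.\ in $a$,
\begin{equation}\label{eq:local}
\big|\tau(z)\wedge\varepsilon a-\varrho(z,\xi)\wedge\varepsilon a\big|\leq Cw(a).
\end{equation}
On the torus, $\varrho$ refers to the quotient distance. Note also that, by symmetry
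and convexity, $\|y\|$ is non-decreasing in each $|y_i|$.

\step{Step 1: The torus.}
Take $a=n/4$. Any site $x$ is within $\varrho$-distance $t_n$ of a vacancy. Cut the
segment between them into boundedly many pieces of length at most $\varepsilon a/2$,
and round their endpoints to the lattice. The strong Markov property and
\eqref{eq:local} give (U).

Now start from one vacancy at $0$, and cut $[0,t_n]$ into boundedly many intervals of
length at most $\varepsilon a/2$. By \eqref{eq:local}, w.o.p.\ all vacancies are within
$\varrho$-distance $t+Cw(n)$ of $0$ at every time $t\leq t_n$. The sites within
Euclidean distance $\sqrt n$ of $(n/2,\dots,n/2)$ are at $\varrho$-distance at least
$t_n-C\sqrt n$ from $0$. This gives (L).

\step{Step 2: The box, upper bound.}
Define the \emph{depth} of $z$ as $\min_i\min(z_i,n+1-z_i)$. It is at most
$\lceil n/2\rceil$. Fix $x$, and let $z_a$ be the site of depth $a$ on a shortest
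segment from the outside of the box to $x$. There are constants $\varepsilon'>0$ and
$a_0$ with the following property, by \eqref{eq:local}. If
$a_0\leq a\leq a'\leq(1+\varepsilon')a$ and $z_a$ is initially empty, then
$\tau(z_{a'})\leq(a'-a)\|e_1\|+Cw(a)$ w.o.p.\ in $a$. Iterate this along a geometric
sequence of depths and use \eqref{eq:w}. For $a_0\leq a\leq b$ and $z_a$ initially
empty, we get
\begin{equation}\label{eq:depth}
\P\big(\tau(z_b)>(b-a)\|e_1\|+Cw(b)\big)\leq C_ka^{-k}.
\end{equation}
Enlarge $a_0$ so that this probability is at most $1/2$ for $a=a_0$.

Let $b$ be the smaller of $\lceil\sqrt n\rceil$ and the depth of $x$. From any
configuration, a given site of depth at most $a_0$ is emptied in unit time with
probability at least $c$. Together with \eqref{eq:depth}, this shows that
$\P(\tau(z_b)\leq C\sqrt n)\geq c$ from any configuration. After
$\lceil\log^2n\rceil$ attempts, $\tau(z_b)\leq Cw(n)$ w.o.p. If $z_b\neq x$, apply
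\eqref{eq:depth} once more, from $z_b$ to $x$. This gives (U).

\step{Step 3: The box, lower bound.}
Start from the fully occupied box. Two sites whose depths differ by $r$ are at
distance at least $r\|e_1\|$ for the norm. Let
$\sqrt n\leq a\leq a'\leq(1+\varepsilon')a$, and suppose that at some time no site of
depth at least $a$ is empty. By \eqref{eq:local}, w.o.p.\ in $n$ no site of depth at
least $a'$ is emptied during the next $\big((a'-a)\|e_1\|-Cw(a)\big)_+$ units of time.
Iterate from depth $\lceil\sqrt n\rceil$ to depth $\lfloor n/2-\sqrt n\rfloor$, and use
\eqref{eq:w}. This gives (L).
\end{proof}

\begin{rem}
The restriction on $q$ enters only through Lemmas~\ref{lem:drift}
and~\ref{lem:cancel}. The duality itself holds for every $q$. For small $q$, the
local cancellations of Lemma~\ref{lem:cancel} no longer compensate for the factor
$|\theta|$ at each site of contact, and we have no bound on $K_t(\xi,\zeta)$ that is
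uniform in the two sets.
\end{rem}

\end{document}
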